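\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}

\title{Inverse Elastic Scattering for a Random Source in an Unknown Anisotropic Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider time-harmonic elastic waves in two and three dimensions, driven by a microlocally isotropic Gaussian source of any order. The stiffness tensor, the matrix-valued mass density and the source are all unknown. The data are the displacement generated by one realization, on an arbitrarily small open set and frequency interval. Suppose that the medium is smooth, its fastest wave is simple, and the source strength is generic and positive in the body. We prove that the data almost surely determine the geometry of the fastest wave and its emission intensity, up to a diffeomorphism fixing the exterior. No condition is placed on the rays. For a generic three-dimensional medium the diffeomorphism is the identity, and the 21 stiffness coefficients, the 6 density coefficients and the strength are determined up to one common scalar function. If the stiffness is isotropic and known, the anisotropic density and the strength are determined completely. The proof uses the transport of high frequency energy, a transversality argument, and the algebra of the Christoffel matrix.
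\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{Inverse Elastic Scattering}{A Random Source in an Unknown Medium}

\section{Introduction}

In an inverse source problem one observes a radiated wave and asks what emitted it. In seismology and acoustic emission testing the source is often irregular and cannot be repeated, so it is natural to model it by one realization of a random field. The body through which the wave travels is usually unknown as well, and it is often anisotropic.

For elastic waves driven by white noise, Bao, Chen and Li \cite{BCL} recovered the mean and variance of the source from statistics over many realizations. Lassas, P\"aiv\"arinta and Saksman \cite{LPS} discovered that a single realization of a random potential can determine the principal symbol of its covariance; see also \cite{CHL}. Li, Helin and Li \cite{LHL} proved such a result for sources in homogeneous media. Li and Li \cite{LL}, whose paper is our starting point, extended it to the planar Navier equation with a known matrix coefficient $M$, interpreted as a load or an anisotropic mass density. That coefficient is not multiplied by the square of the frequency, so it does not change the rays and the Born series converges. Li, Liu and Ma \cite{LLM} treated an unknown random potential with the help of incident waves. Recently Qiu, Xu and Zhao \cite{QXZ} allowed a variable nontrapping sound speed, using ensemble statistics. In all these works the wave speeds are known.

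Results for an unknown medium use other data. Helin, Lassas, Oksanen and Saksala \cite{HLOS} recover a nontrapping metric from long time correlations of a scalar wave driven by space-time white noise. M\"uller and Hohage \cite{MH} recover a potential from covariances on two surfaces. Separately observed point sources filling the body determine a scalar speed \cite{ISTU}, and the corresponding travel times determine the Finsler geometry of the fastest elastic wave \cite{dHILS}. A single deterministic source and a medium have been recovered together under structural constraints \cite{GLL,Mo}. For anisotropic elasticity with active measurements, there are results for piecewise homogeneous or analytic media \cite{CNO,dHNZ} and for the linearized problem \cite{LMOSZ}. We know of no earlier theorem in which one passive measurement determines a smooth anisotropic elastic medium. This paper proves such a theorem.

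Let $n\in\{2,3\}$. The displacement satisfies
\begin{equation}\label{a1}
\nabla\cdot(C\nabla u)+\omega^2\rho u-Mu=f\quad\text{in }\R^n,
\end{equation}
where $(\nabla\cdot(C\nabla u))_i=\partial_j(C_{ijkl}\partial_lu_k)$, with summation over repeated indices. The Christoffel matrix is $\Gamma_{ik}(x,\xi)=C_{ijkl}(x)\xi_j\xi_l$. The stiffness is isotropic if $\Gamma=\mu|\xi|^2I+(\lambda+\mu)\xi\xi^\top$ with $\mu>0$ and $\lambda+\mu>0$. Equation \eqref{a1} reduces to that of \cite{LL} when $n=2$, $\rho=I$, and $C$ is constant and isotropic.

\begin{assumption}\label{as1}
The set $D$ is bounded and open with smooth boundary, and $\Omega=\R^n\setminus\overline D$ is connected. The coefficients are real and smooth on $\R^n$, $C_{ijkl}=C_{jikl}=C_{klij}$, and $\rho,M$ are symmetric matrices. In $\Omega$ we have $\rho=I$, $M=0$, and $C$ is isotropic with given constants $\lambda_0,\mu_0$. For all $x$ and $\xi\ne0$, the matrices $\rho$ and $\Gamma$ are positive definite, and the largest root $\tau$ of $\det(\tau\rho-\Gamma)=0$ is simple.
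\end{assumption}

\begin{assumption}\label{as2}
The source $f$ is a centered, $\R^n$-valued, generalized Gaussian random function supported in $\overline D$. Its covariance operator is a classical pseudo-differential operator with principal symbol $\phi(x)|\xi|^{-m}I$. The order $m\in\R$ is arbitrary. The strength $\phi\in C^\infty(\R^n)$ is nonnegative, supported in $\overline D$, and not identically zero.
\end{assumption}

Denote the largest root by $p(x,\xi)^2$, with $p>0$, and define the polarization $e$ and the emission intensity $a$ of the fastest wave by
\begin{equation}\label{a2}
\Gamma e=p^2\rho e,\qquad e\cdot\rho e=1,\qquad a(x,\xi)=\phi(x)|\xi|^{-m}|e(x,\xi)|^2 .
\end{equation}
We impose the Kupradze--Sommerfeld condition on the compressional and shear parts of $u$:
\begin{equation}\label{a3}
\lim_{r\to\infty}r^{\frac{n-1}2}(\partial_ru_\alpha-{\rm i}\kappa_\alpha u_\alpha)=0,\qquad r=|x|,\quad\alpha={\rm p},{\rm s},
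\end{equation}
where $\kappa_{\rm p}=\omega(\lambda_0+2\mu_0)^{-1/2}$ and $\kappa_{\rm s}=\omega\mu_0^{-1/2}$.

\emph{The direct problem} is to solve \eqref{a1} and \eqref{a3}. It is uniquely solvable for $\omega>0$ outside a discrete set. \emph{The inverse problem} is to find the medium and the source from the following data.

\begin{assumption}\label{as3}
For one realization of $f$, the displacement $u(x,\omega)$ is known for $x$ in a nonempty open set $U\subset\Omega$ and for $\omega$ in an interval $(\omega_1,\omega_2)\subset(0,\infty)$, apart from a discrete set.
\end{assumption}

Section 2 defines \emph{typical} realizations. They have probability one, and the definition does not involve the medium, so the null sets below do not depend on the media being compared. A tilde marks a second medium and source, with the same $D,\lambda_0,\mu_0$. For a diffeomorphism $\psi$ we write $\psi_\sharp(y,\eta)=(\psi(y),d\psi(y)^{-\top}\eta)$. Our main result is the following.

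\begin{theorem}\label{th1}
Let two media and two sources satisfy Assumptions \ref{as1} and \ref{as2}, with $\phi,\tilde\phi>0$ in $D$. Let $\phi$ be nondegenerate for the first medium (Definition \ref{nd}). If typical realizations of the two sources produce the same data, then $\tilde m=m$, and there is a diffeomorphism $\psi$ of $\R^n$, equal to the identity in $\Omega$, such that
\begin{equation}\label{a4}
\tilde p=p\circ\psi_\sharp,\qquad\tilde a=a\circ\psi_\sharp .
\end{equation}
Nondegeneracy is generic. There is $N=N(n)$ such that, for every medium, every $m$ and every strength $\phi$ positive in $D$, the strength $\exp(q)\phi$ is nondegenerate for almost every polynomial $q$ of degree at most $N$. The nondegenerate strengths form a dense $G_\delta$ in the $C^\infty$ topology among the strengths positive in $D$.
\end{theorem}

The second theorem removes $\psi$. \emph{Regular} pairs $(C,\rho)$ are defined in Section 6. For each matrix $\rho$, scalar or not, all tensors $C$ outside a proper algebraic subset of $\R^{21}$ give regular pairs. Hence the hypothesis of (i) holds for a residual set of stiffness fields.

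\begin{theorem}\label{th2}
Under the hypotheses of Theorem \ref{th1}, $\psi$ is the identity in each of the following cases.
\begin{enumerate}
\item[(i)] $n=3$ and $(C(x),\rho(x))$ is regular for a dense set of $x\in D$. Then
\[
(\tilde C,\tilde\rho,\tilde\phi)=k\,(C,\rho,\phi)
\]
for a smooth scalar function $k>0$.
\item[(ii)] Both densities are scalar and $m\neq0$. Then $\tilde p=p$ and $\tilde\phi/\tilde\rho=\phi/\rho$.
\item[(iii)] Both stiffness tensors are isotropic. Then
\[
\frac{\tilde\rho}{\tilde\lambda+2\tilde\mu}=\frac{\rho}{\lambda+2\mu},\qquad
\frac{\tilde\phi}{\tilde\lambda+2\tilde\mu}=\frac{\phi}{\lambda+2\mu}.
\]
If also $\tilde C=C$ and $\tilde M=M$, then the two realizations coincide.
\end{enumerate}
\end{theorem}

There is no smallness, convexity or nontrapping hypothesis, and conjugate points are allowed. The slower waves may cross in any way. No genericity is required of the second medium or source. Part (iii) solves the problem of \cite{LL} for a true anisotropic mass density, and that density need not be known. Unlike \cite{LL}, we use the complex displacement rather than its amplitude, and we require smooth coefficients. We do not recover $M$ or the factor $k$; the latter equals one if, for example, $\det\rho$ is known.

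The proof has three steps. First, one realization determines $a$ as a function of travel time along each ray that reaches $\Omega$. This step follows the ideas of \cite{LPS} and of the semiclassical theory of passive imaging and Wigner measures \cite{CdV,GMMP}. Second, these functions reveal which rays pass through the same point. Indeed, over one point their time derivatives depend on the direction through finitely many parameters, and for generic $\phi$ no curve transversal to the rays can imitate this behavior. This is the main new argument. Third, we pass from $p$ and $a$ to the coefficients. Here we follow the algebraic viewpoint of \cite{dHILV}. The three-dimensional uniqueness statement there is conditional on a conjecture, so we prove the auxiliary lemmas that we need.

Section 2 contains preliminaries, and Section 3 treats the direct problem. Section 4 computes the high frequency energy. Sections 5 and 6 prove Theorems \ref{th1} and \ref{th2}, and Section 7 concludes.

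\section{Preliminaries}

For $V\subset\R^n$ put $\dot T^*V=V\times(\R^n\setminus0)$. The pairing $\langle\cdot,\cdot\rangle$ extends the $L^2$ inner product.

\subsection{Pseudo-differential operators}

Let $\Psi^j$ be the classical matrix operators of order $j$ with symbol estimates uniform in $x$. The parameter $h$ tends to zero through the values $2^{-j}$, and $\Op$ is the semiclassical Weyl quantization \cite{Zw}. We call $A_h$ \emph{localized with leading symbol $b$} if
\[
A_h=\Op(b+hb_h)+O(h^\infty).
\]
Here $b$ and $b_h$ are bounded with all derivatives, uniformly in $h$, and vanish for $\xi$ outside a fixed compact subset of $\R^n\setminus0$. The remainder is measured from $H^{-s}$ to $H^s$, for every $s$. The product of $A_h$ with an element of $\Psi^j$ is $h^{-j}$ times a localized operator, and leading and principal symbols multiply.

Let $\mathcal B$ be the Besov space $B^{(m-n)/2}_{2,\infty}$. A tempered distribution $g\in\bigcup_sH^s$ belongs to $\mathcal B$ when $h^{n-m}\|\chi(hD)g\|_{L^2}^2$ is bounded, where $\chi$ is a Littlewood--Paley cutoff. By interpolation, an operator bounded on every $H^s$ is bounded on $\mathcal B$. The $L^2$ bound for $\Op(b)$ gives
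\begin{equation}\label{b1}
h^{n-m}|\langle A_hg,g\rangle|\le\big(c\sup|b|+O(h^{1/2})\big)\|g\|_{\mathcal B}^2,
\end{equation}
where $c$ depends only on $m$ and on the compact set containing the $\xi$-supports.

\subsection{Generalized Gaussian random functions}

A realization $f$ is \emph{typical} if it is supported in $\overline D$, belongs to $\mathcal B$, and satisfies
\begin{equation}\label{b2}
\lim_{h\to0}h^{n-m}\langle\Op(b)f,f\rangle=(2\pi)^{-n}\int\tr b(x,\xi)\,\phi(x)|\xi|^{-m}\,dx\,d\xi
\end{equation}
for every matrix symbol $b\in C_c^\infty(\dot T^*\R^n)$. Only these properties are used after this subsection.

\begin{lemma}\label{le1}
Under Assumption \ref{as2}, almost every realization is typical.
\end{lemma}

\begin{proof}
The covariance operator $\mathcal C$ has a compactly supported kernel, so $\mathbb E\|f\|^2_{H^{-s}}<\infty$ for large $s$. Put $A=\Op(b)$, where $b$ is as in Section 2.1. Let $\bar A$ be the operator with the conjugate kernel; its symbol is $\overline{b(x,-\xi)}$. The Gaussian moment formula gives
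\[
\mathbb E\langle Af,f\rangle=\tr(A\mathcal C),\qquad
\operatorname{Var}\langle Af,f\rangle=\tr(A\mathcal CA^*\mathcal C)+\tr(A\mathcal C\bar A\mathcal C).
\]
We have $A\mathcal C=h^m\Op(b\phi|\xi|^{-m}+O(h))$, with the error in the Schwartz class, and likewise for $A^*$ and $\bar A$. By the trace and Hilbert--Schmidt formulas, the mean of $h^{n-m}\langle Af,f\rangle$ tends to the right side of \eqref{b2}, and its variance is $O(h^n)$. These variances are summable. Thus \eqref{b2} holds almost surely for any countable family of symbols.

Taking $b=\chi(\xi)^2I$ shows that $f\in\mathcal B$. Now take a family that is dense in the uniform norm, with supports in each member of a compact exhaustion of $\dot T^*\R^n$. Estimate \eqref{b1} extends \eqref{b2} to all $b$.
\end{proof}

\subsection{The rays of the fastest wave}

Since the root $p^2$ is simple, $p$ and $|e|^2$ are smooth on $\dot T^*\R^n$ and real analytic in $\xi$. The function $p$ is homogeneous of degree one in $\xi$. Let $\Phi_t$ be the flow of
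\[
H_p=\partial_\xi p\cdot\partial_x-\partial_xp\cdot\partial_\xi .
\]
It is complete, and it preserves $p$, the form $\xi\cdot dx$ and the measure $dx\,d\xi$. We write $\pi$ for the projection $(x,\xi)\mapsto x$.

\begin{lemma}\label{le2}
Every $y\in\R^n$ equals $\pi\Phi_t(x,\xi)$ for some $t\in\R$ and $(x,\xi)\in\dot T^*\Omega$.
\end{lemma}

\begin{proof}
For fixed $x$, $p^2$ is the maximum of the positive definite quadratic forms $\xi\mapsto e\cdot\Gamma(x,\xi)e$ over $e\cdot\rho e=1$. Being smooth, it has a positive definite Hessian. So $p$ is dual to a Finsler metric, as in \cite{dHILS}. This metric is comparable to the Euclidean one and hence complete. By the Hopf--Rinow theorem \cite[Chapter 6]{BCS}, a geodesic joins any point of $\Omega$ to $y$.
\end{proof}

\section{The direct scattering problem}

We solve the direct problem by the standard resolvent gluing of scattering theory \cite[Chapter 4]{DZ}, and then transfer the data to the time domain. Put
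\[
\mathcal L=-\nabla\cdot C\nabla+M,\qquad P=\rho^{-1/2}\mathcal L\rho^{-1/2}.
\]
The operator $P$ is elliptic, self-adjoint on $H^2$, and bounded below by G\aa rding's inequality. For $\omega$ in the open first quadrant,
\[
R(\omega)=(\mathcal L-\omega^2\rho)^{-1}=\rho^{-1/2}(P-\omega^2)^{-1}\rho^{-1/2}
\]
maps $H^s$ to $H^{s+2}$ for every $s$.

\begin{theorem}\label{th3}
Let $f$ be a distribution supported in $\overline D$. Then $u(\cdot,\omega)=-R(\omega)f$ continues meromorphically to $\Re\omega>0$ as a distribution. For $\omega>0$ outside a discrete set independent of $f$, it is the unique solution of \eqref{a1} and \eqref{a3}.
\end{theorem}

\begin{proof}
Let $R_0(\omega)$ be convolution with the radiating Green tensor of the exterior medium. It is holomorphic in $\Re\omega>0$ as a map $H^s_{\rm comp}\to H^{s+2}_{\rm loc}$, and it is the free resolvent in the first quadrant. Take a ball $B\supset\overline D$ and $\chi_0,\chi_1,\chi_2\in C_c^\infty(B)$, with $\chi_0=1$ near $\overline D$ and $\chi_{j+1}=1$ near the support of $\chi_j$. Set
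\[
\mathcal T(\omega)=(1-\chi_0)R_0(\omega)(1-\chi_1)+\chi_2R(\omega_0)\chi_1,\qquad\arg\omega_0=\pi/4 .
\]
Then $(\mathcal L-\omega^2\rho)\mathcal T=I+\mathcal K$, where
\[
\mathcal K=-[\mathcal L,\chi_0]R_0(\omega)(1-\chi_1)+\big([\mathcal L,\chi_2]+(\omega_0^2-\omega^2)\rho\chi_2\big)R(\omega_0)\chi_1 .
\]
On distributions supported in $\overline B$, the operator $\mathcal K$ gains one derivative and preserves this support condition. It is therefore compact on $L^2(B)$, and $\|\mathcal K(\omega_0)\|=O(|\omega_0|^{-1})$. Fix a large $\omega_0$. The analytic Fredholm theorem shows that $(I+\mathcal K)^{-1}$ is meromorphic on $L^2(B)$. The formula
\[
(I+\mathcal K)^{-1}=\sum_{j<l}(-\mathcal K)^j+(I+\mathcal K)^{-1}(-\mathcal K)^l
\]
extends it to elements of $H^{-l}$ supported in $\overline B$. Thus $u=-\mathcal T(I+\mathcal K)^{-1}f$ solves \eqref{a1}, satisfies \eqref{a3} for real $\omega$, and equals $-R(\omega)f$ in the first quadrant.

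Suppose that $\omega>0$ is not a pole and that $u_0$ is a radiating solution with zero source. Each $g\in C_c^\infty(B)$ is the source of a radiating solution. Betti's formula and \eqref{a3} give $\int u_0\cdot g=0$. So $u_0=0$ in $B$, and then in $\Omega$ by analyticity.
\end{proof}

Define $v(t)=\cos(t\sqrt P)\rho^{-1/2}f$. It is even in $t$ and grows at most exponentially in some $H^{-s}$.

\begin{lemma}\label{le3}
If two media and two sources produce the same data, then $u=\tilde u$ in $\Omega$ for $\omega$ in the first quadrant, and $v=\tilde v$ in $\R\times\Omega$.
\end{lemma}

\begin{proof}
In the connected set $\Omega$, the difference $u-\tilde u$ solves an elliptic system with constant coefficients, so it is analytic in $x$. It therefore vanishes in $\Omega$ at the measured frequencies, and at all others by meromorphy. For $\Re\omega>0$ and large $\Im\omega$,
\[
\int_0^\infty\exp({\rm i}\omega t)v(t)\,dt={\rm i}\omega\rho^{1/2}u(\cdot,\omega).
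\]
The Laplace transform is injective, and $\rho=\tilde\rho=I$ in $\Omega$.
\end{proof}

\section{The high frequency energy}

In this section we follow the energy of the fastest wave, without diagonalizing the other modes. Let $\Lambda_1=(\rho^{-1/2}\Gamma\rho^{-1/2})^{1/2}$. Its largest eigenvalue is $p$, with spectral projection $\Pi=\rho^{1/2}ee^\top\rho^{1/2}$.

Since $\Lambda_1>0$, the map $Y\mapsto\Lambda_1Y+Y\Lambda_1$ is invertible. Solving successively for the terms of the symbol, we obtain a self-adjoint $\Lambda\in\Psi^1$ with principal symbol $\Lambda_1$ and $\Lambda^2-P\in\Psi^{-\infty}$. The construction is local, so the symbol over $\Omega$ is the same for all media, modulo order $-\infty$. Set
\[
w(t)=\exp(-{\rm i}t\Lambda)\rho^{-1/2}f .
\]
By Duhamel's formula, $v-\cos(t\Lambda)\rho^{-1/2}f$ is smooth in $t$ with values in $H^\infty$. If $\Lambda^{-1}$ denotes a parametrix, it follows that
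\begin{equation}\label{d1}
w(t)=v(t)+{\rm i}\Lambda^{-1}\partial_tv(t)\quad\text{modulo }H^\infty .
\end{equation}

\begin{theorem}\label{th4}
Let $f$ be typical. For every $t\in\R$ and scalar $b\in C_c^\infty(\dot T^*\R^n)$,
\begin{equation}\label{d2}
\lim_{h\to0}h^{n-m}\langle\Op(b\Pi)w(t),w(t)\rangle=(2\pi)^{-n}\int b\,(a\circ\Phi_{-t})\,dx\,d\xi .
\end{equation}
\end{theorem}

\begin{proof}
We first find $\hat\Pi\in\Psi^0$ with principal symbol $\Pi$ and $[\Lambda,\hat\Pi]\in\Psi^{-1}$, by the usual decoupling argument \cite{Ta}. Let $\Pi_0$ be any quantization of $\Pi$, and put $\Pi_1=3\Pi_0^2-2\Pi_0^3$. Then $\Pi_1^2-\Pi_1\in\Psi^{-2}$. Commuting this relation with $\Lambda$ shows that the principal symbol $\sigma$ of $[\Lambda,\Pi_1]\in\Psi^0$ satisfies $\sigma=\sigma\Pi+\Pi\sigma$. So $\sigma$ is off-diagonal with respect to $\Pi$. Since $p$ is separated from the other eigenvalues, $[\Lambda_1,\sigma_1]=-\sigma$ has a smooth solution $\sigma_1$ of degree $-1$. Adding a quantization of $\sigma_1$ to $\Pi_1$ gives $\hat\Pi$.

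Put $b_s=b\circ\Phi_{t-s}$ and $A_s=\hat\Pi\Op(b_s)\hat\Pi$. Then
\[
\frac d{ds}\langle A_sw(s),w(s)\rangle=\langle(\partial_sA_s+{\rm i}[\Lambda,A_s])w(s),w(s)\rangle .
\]
The terms containing $[\Lambda,\hat\Pi]$ are $h$ times localized operators. Since $b_s$ is scalar, the operator on the right is localized with leading symbol
\[
\Pi\big(\partial_sb_s+\partial_\xi\Lambda_1\cdot\partial_xb_s-\partial_x\Lambda_1\cdot\partial_\xi b_s\big)\Pi=(\partial_sb_s+H_pb_s)\Pi=0 .
\]
Here we used $\Pi(d\Lambda_1)\Pi=(dp)\Pi$. The function $w(s)$ is bounded in $\mathcal B$ for bounded $s$. So \eqref{b1} gives
\[
h^{n-m}\langle A_tw(t),w(t)\rangle-h^{n-m}\langle\rho^{-1/2}A_0\rho^{-1/2}f,f\rangle\to0 .
\]
The two operators here have leading symbols $b\Pi$ and $(b\circ\Phi_t)ee^\top$. Now apply \eqref{b1} and \eqref{b2}, and change variables by $\Phi_t$.
\end{proof}

\begin{corollary}\label{co1}
If typical realizations produce the same data in two media, then $\tilde m=m$ and
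\begin{equation}\label{d3}
a\circ\Phi_t=\tilde a\circ\tilde\Phi_t\quad\text{on }\dot T^*\Omega\text{ for all }t\in\R .
\end{equation}
In particular, if $(C,\rho)$ is known, the data determine every strength $\phi\ge0$.
\end{corollary}

\begin{proof}
By Lemma \ref{le3}, \eqref{d1} and pseudolocality, $w(t)-\tilde w(t)$ is smooth in $\Omega$. Also $\Pi=\tilde\Pi$ over $\Omega$. For $b$ supported over $\Omega$, the two quadratic expressions in \eqref{d2} therefore differ by $O(h^\infty)$.

If $m<\tilde m$, this forces $a\circ\Phi_t=0$ on $\dot T^*\Omega$ for all $t$. Then $\phi=0$ by Lemma \ref{le2}, a contradiction. By symmetry $m=\tilde m$, and \eqref{d3} follows. The last assertion follows from \eqref{d3} and Lemma \ref{le2}.
\end{proof}

\section{The analysis of the intensity along the rays}

We now show that \eqref{d3} implies \eqref{a4}. Fix $m$, let $\phi>0$ in $D$, and define on $\dot T^*D$
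\[
\ell_i=H_p^{\,i}\log a=\frac{d^i}{dt^i}\Big|_{t=0}\log a\circ\Phi_t,\qquad i\ge0 .
\]

Let $Z$ be the set of pointwise values $(C,\rho,\phi)$ for which $\phi>0$ and the last sentence of Assumption \ref{as1} holds. It is an open subset of a finite-dimensional space, and $p$ and $\log a$ are smooth functions on $Z\times(\R^n\setminus0)$. Let $\mathcal J$ be the manifold of $2n$-jets, at one point, of maps $\R^n\to Z$. There are smooth functions $\mathcal F_i$ on $\mathcal J\times(\R^n\setminus0)$, \emph{the same for all media and strengths}, such that
\begin{equation}\label{e1}
\ell_i(x,\xi)=\mathcal F_i\big(j_x^{2n}(C,\rho,\phi),\xi\big),\qquad0\le i\le2n .
\end{equation}
Put $r=\dim\mathcal J+2n$ and $N=r+2n$. Note that $N\ge8n+1$.

\begin{definition}\label{nd}
The strength $\phi$ is nondegenerate for the medium if the following two conditions hold.
\begin{enumerate}
\item[(N1)] Let $\gamma(s)=(x(s),\xi(s))$ be a smooth curve in $\dot T^*D$. Suppose that, for some $\zeta\in\mathcal J$, $\eta\in\R^n\setminus0$ and $\eta_1\in\R^n$,
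\begin{equation}\label{e2}
\ell_i(\gamma(s))=\mathcal F_i(\zeta,\eta+s\eta_1)+O(s^{r+1}),\qquad0\le i\le2n .
\end{equation}
Then $x'(0)$ is a multiple of $\partial_\xi p(\gamma(0))$.
\item[(N2)] If $x,y\in D$ and $\ell_i(x,\xi)=\ell_i(y,\eta)$ for $0\le i\le4n$, then $x=y$.
\end{enumerate}
\end{definition}

Condition (N2) is a generic observability property of the kind studied in \cite{Ae}. Condition (N1) is the one that detects the fibers of $\dot T^*D$.

\begin{lemma}\label{le4}
The genericity assertions of Theorem \ref{th1} hold.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of real polynomials of degree at most $N$. We use the following fact. Suppose that $G:\mathcal P\times\mathcal Y\to\R^l$ is smooth, that each $G(\cdot,y)$ is affine and onto, and that $\dim\mathcal Y<l$. Then $G^{-1}(0)$ is a manifold of dimension less than $\dim\mathcal P$, so its projection to $\mathcal P$ has measure zero. Replacing $\phi$ by $\exp(q)\phi$ leaves $p$ unchanged and adds $H_p^{\,i}q$ to $\ell_i$.

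For (N1), let $\mathcal Y$ consist of the triples $(\zeta,\eta,\eta_1)$ together with the $r$-jets of curves $\gamma$ for which $x'(0)$ and $\partial_\xi p(\gamma(0))$ are linearly independent. Then
\[
\dim\mathcal Y=2n(r+1)+r,
\]
whereas \eqref{e2} consists of $l=(2n+1)(r+1)=\dim\mathcal Y+1$ equations. Their linear part in $q$ is
\[
q\mapsto\Big(\partial_s^j\partial_t^i\,q\big(\pi\Phi_t\gamma(s)\big)\Big|_{s=t=0}\Big)_{0\le i\le2n,\ 0\le j\le r}.
\]
The map $(s,t)\mapsto\pi\Phi_t\gamma(s)$ is an immersion at the origin. Hence every $N$-jet in $(s,t)$ is the pullback of an element of $\mathcal P$, and the linear part is onto.

For (N2), let $\mathcal Y$ be the set of pairs $(x,\xi),(y,\eta)$ in $\dot T^*D$ with $x\ne y$. It has dimension $4n$, and there are $4n+1$ equations. Polynomials of degree at most $8n+1$ realize arbitrary $4n$-jets at two distinct points, and $\partial_\xi p\ne0$. So the linear part is again onto.

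Thus $\exp(q)\phi$ is nondegenerate for almost every $q$. Letting $q\to0$ gives density. Both manifolds $\mathcal Y$ are independent of $\phi$ and are countable unions of compact sets. The strengths for which the equations have a solution in a given compact set form a closed set. This proves the $G_\delta$ assertion.
\end{proof}

\emph{Proof of Theorem \ref{th1}.} Corollary \ref{co1} gives $\tilde m=m$ and \eqref{d3}. For $t\in\R$ define
\[
\mathcal O_t=\tilde\Phi_t(\dot T^*\Omega),\qquad\Theta_t=\Phi_t\circ\tilde\Phi_{-t}.
\]
The set $\mathcal O_t$ is open, and the diffeomorphism $\Theta_t$ preserves $\xi\cdot dx$. Since $p=\tilde p$ over $\Omega$, we have on $\mathcal O_t$
\begin{equation}\label{e3}
p\circ\Theta_t=\tilde p,\qquad a\circ\Phi_s\circ\Theta_t=\tilde a\circ\tilde\Phi_s\quad\text{for all }s\in\R .
\end{equation}
Both intensities are positive exactly over $D$. So $\Theta_t$ maps $\mathcal O_t\cap\dot T^*D$ into $\dot T^*D$, and there $\ell_i\circ\Theta_t=\tilde\ell_i$ for all $i$.

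\emph{Step 1: $\Theta_t$ preserves fibers locally.} Let $(y,\eta)\in\mathcal O_t$ with $y\in D$, and let $\eta_1\in\R^n$. Put
\[
\gamma(s)=(x(s),\xi(s))=\Theta_t(y,\eta+s\eta_1).
\]
By \eqref{e1} for the second medium, $\gamma$ satisfies \eqref{e2} with $\zeta=j_y^{2n}(\tilde C,\tilde\rho,\tilde\phi)$. By (N1), $x'(0)=c\,\partial_\xi p$ for some $c\in\R$. The canonical form vanishes on fibers and is preserved by $\Theta_t$, so
\[
0=\xi(0)\cdot x'(0)=c\,p(\gamma(0)).
\]
Thus $c=0$, which proves
\begin{equation}\label{e4}
\partial_\eta(\pi\Theta_t)=0\quad\text{on }\mathcal O_t\cap\dot T^*D .
\end{equation}

Consider a product $V\times V'$ of small balls on which \eqref{e4} holds. There $\pi\Theta_t(y,\eta)=\psi_V(y)$ for a smooth map $\psi_V$. Preservation of the canonical form reads $\eta=d\psi_V(y)^\top\xi$. Since $\eta$ ranges over an open set, $d\psi_V$ is invertible, and $\Theta_t=(\psi_V)_\sharp$ on $V\times V'$.

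\emph{Step 2: the local maps agree.} By \eqref{e3} and analyticity in $\eta$, the identities
\[
\tilde p=p\circ(\psi_V)_\sharp,\qquad\tilde a=a\circ(\psi_V)_\sharp
\]
hold on all of $\dot T^*V$, including any trapped directions. The map $(\psi_V)_\sharp$ is symplectic, so $\tilde\ell_i=\ell_i\circ(\psi_V)_\sharp$ on $\dot T^*V$ for every $i$. By (N2), any two of the local maps defined at $y$ have the same value there, even if they come from different rays or times. By Lemma \ref{le2} for the second medium, their domains cover $D$. They define a local diffeomorphism $\psi:D\to D$ satisfying \eqref{a4}.

\emph{Step 3: extension across the boundary.} Let $y_0\in\partial D$, and let $\eta_0$ be the inward normal. The ray velocity at $(y_0,\eta_0)$ is a positive multiple of $\eta_0$. Choose a small $t>0$ and then a small product neighborhood $V\times V'$ of $(y_0,\eta_0)$. The backward $\tilde p$-rays of duration $t$ from this neighborhood end in $\Omega$, and those that start in $\overline\Omega$ stay there.

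Since $H_p=H_{\tilde p}$ over $\overline\Omega$, the map $\Theta_t$ is the identity at the points of $V\times V'$ over $\overline\Omega$. Together with \eqref{e4}, this gives $\partial_\eta(\pi\Theta_t)=0$ on all of $V\times V'$. The resulting local diffeomorphism equals $\psi$ in $V\cap D$ and the identity in $V\cap\overline\Omega$. Hence $\psi$, extended by the identity, is a proper local diffeomorphism of $\R^n$. It is a covering map, and therefore a diffeomorphism. Lemma \ref{le4} completes the proof. \endproof

\section{The analysis of the Christoffel matrix}

It remains to study \eqref{a4} at one point. With $L=d\psi(y)^{-\top}$, it reads
\begin{equation}\label{f1}
\tilde p(\xi)=p(L\xi),\qquad\tilde a(\xi)=a(L\xi),
\end{equation}
where the coefficients are frozen at $y$ and $\psi(y)$, respectively. We show that $L$ is conformal, that is, a multiple of an orthogonal matrix. Until the proof of Theorem \ref{th2}, we take $n=3$, allow complex vectors, and use the bilinear dot product.

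Put $W(e,\xi)=e\cdot\Gamma(\xi)e$. The symmetries of $C$ give $W(e,\xi)=W(\xi,e)$. Thus $W(e,\xi)=\hat W(ee^\top,\xi\xi^\top)$ for a symmetric bilinear form $\hat W$ on the six-dimensional space of symmetric matrices. If $W=0$, then $C_{ijkl}=-C_{ilkj}$, which together with $C_{ijkl}=C_{jikl}$ forces $C=0$. So $C\mapsto\hat W$ is an isomorphism of 21-dimensional spaces. Define
\[
E(\tau,\xi)=\tau\rho-\Gamma(\xi),\qquad X=\{(\tau,\xi)\in\C^4\setminus0:\det E=0\},
\]
and let $\Sigma\subset X$ be the set where $E$ has rank one. Both sets are invariant under the scaling $(\tau,\xi)\mapsto(s^2\tau,s\xi)$, $s\in\C\setminus0$.

\begin{definition}
The pair $(C,\rho)$ is regular if the following two conditions hold.
\begin{enumerate}
\item[(R1)] On $\{\xi\ne0\}$, the map $E$ does not vanish and is transversal to the manifolds of complex symmetric matrices of rank one and of rank two. Moreover, $\xi\cdot\xi\ne0$ on $\Sigma$.
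\item[(R2)] The form $\hat W$ is nondegenerate. If $T\in GL_3(\C)$ and $W(Te,\xi)$ is symmetric in $(e,\xi)$, then $T$ is scalar.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le5}
For each $\rho$, the tensors $C$ for which $(C,\rho)$ is not regular lie in a proper algebraic subset of $\R^{21}$.
\end{lemma}

\begin{proof}
In $\C^{21}$ the exceptional set is constructible, by Chevalley's theorem. So it suffices to show that it has measure zero.

For $\xi\ne0$, the map $C\mapsto\Gamma(\xi)$ is onto. By parametric transversality, for almost every $C$ the map $E$ is transversal to all rank strata, both on $\{\xi\ne0\}$ and on its submanifold $\{\xi\cdot\xi=0\}$. Rank zero has codimension six and is therefore not attained. Rank one has codimension three, so its preimage in the three-dimensional submanifold is discrete. Being invariant under scaling, that preimage is empty. This gives (R1).

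Nondegeneracy of $\hat W$ is generic. The symmetry in (R2) says that $\hat T:Y\mapsto TYT^\top$ is self-adjoint for $\hat W$. The semisimple part of $\hat T$ is a polynomial in $\hat T$, so it is then self-adjoint too. Hence we need only consider nonscalar $T$ that are diagonalizable or unipotent, modulo scalars.

Let $T$ be diagonalizable, with eigenvalues $t_1\neq t_2$ and $t_3$. The eigenspaces of $\hat T$ are $\hat W$-orthogonal. If their dimensions are $d_i$, the admissible forms $\hat W$ fill a space of dimension $\sum d_i(d_i+1)/2$. When all six eigenvalues $t_it_j$ are distinct, this dimension is 6, and $T$ has 8 parameters. Otherwise $T$ has at most 7 parameters. Since $t_1^2\ne t_1t_2$ and $t_1t_3\ne t_2t_3$, every $d_i\le4$, and the dimension is at most 13.

The unipotent matrices have 6 parameters, and $\hat T$ has Jordan blocks of sizes $(5,1)$ or $(3,2,1)$. In the first case the kernel and range of $\hat T-I$ have dimensions 2 and 4 and meet in a line. In the second they have dimension 3 and meet in a plane. Their orthogonality imposes 8 linear conditions on $\hat W$ in both cases, leaving dimension at most 13.

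The exceptional set thus has dimension at most $\max(8+6,7+13,6+13)=20$.
\end{proof}

We record the local consequences of (R1). The set $\Sigma$ is an algebraic curve, hence a finite union of scaling orbits, and $X\setminus\Sigma$ is smooth. On $X\setminus\Sigma$ we have locally $\adj E=\nu\nu^\top$, where $\nu$ spans $\ker E$ and is holomorphic and unique up to sign.

Near a point of $\Sigma$ there is an invertible holomorphic matrix $A$ with $A^\top EA=\operatorname{diag}(1,F)$, where $F$ is a symmetric $2\times2$ matrix. Transversality means that $F_{11},F_{12},F_{22}$ are part of a coordinate system. The hypersurface $X$ is then parametrized by
\begin{equation}\label{f2}
(F_{11},F_{12},F_{22})=(s_1^2,s_1s_2,s_2^2),\qquad\nu=(\det A)^{-1}A\,(0,s_2,-s_1)^\top .
\end{equation}
So the local fundamental group of $X\setminus\Sigma$ is $\mathbb Z/2$, and $\nu$ changes sign along its generator. The next proof uses the classical relation between symmetric determinants and double covers branched at nodes \cite{Ca}.

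\begin{lemma}\label{le6}
Assume (R1). Let $\tilde E=\tau\tilde\rho-\tilde\Gamma(\xi)$, where $\tilde\rho$ is positive definite and $\tilde\Gamma$ is any symmetric matrix of quadratic forms. Suppose that $\det\tilde E(p(\xi)^2,\xi)=0$ for real $\xi\neq0$. Then $\tilde E=S^\top ES$ for a constant $S\in GL_3(\C)$. Moreover, $X$ is irreducible and $\Sigma$ consists of 16 orbits.
\end{lemma}

\begin{proof}
By constant congruences we may assume $\rho=\tilde\rho=I$. Put $\delta=\det E$. It is irreducible, since two factors would vanish together on a set of dimension at least two, consisting of singular points. The monic cubics $\delta$ and $\det\tilde E$ share a root for all real $\xi$, so their resultant vanishes. Hence $\det\tilde E=\delta$.

\emph{The points of rank one.} Suppose that $\tilde E$ has rank at most one at a point of $X$. Then $d\delta=0$ there, so the point lies in $\Sigma$, and the Hessian of $\delta$ has rank three. This excludes rank zero. Writing $\delta$ as a unit times $\tilde F_{11}\tilde F_{22}-\tilde F_{12}^2$, we also see that the three differentials $d\tilde F_{ij}$ are independent. So $\tilde E$ is transversal to the matrices of rank one.

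Consider the five quadratic equations
\[
\tilde\Gamma(\xi)+\beta\beta^\top\in\C I,\qquad[\xi:\beta]\in\mathbb P^5 .
\]
They say that $\tilde E(\tau,\xi)=\beta\beta^\top$ for some $\tau$. Every solution has $\xi\ne0$ and $\beta\neq0$. Each orbit of points of rank one gives exactly two solutions $[\xi:\pm\beta]$, and these are simple by transversality. By B\'ezout's theorem there are 32 solutions, hence 16 orbits. The same count applies to $E$. Therefore $\tilde E$ has rank one exactly on $\Sigma$.

\emph{A polynomial intertwiner.} On $X\setminus\Sigma$, write locally $\adj\tilde E=\tilde\nu\tilde\nu^\top$. The matrix $Y=\nu\tilde\nu^\top$ is defined up to sign. By \eqref{f2}, both $\nu$ and $\tilde\nu$ change sign along the local generator at each point of $\Sigma$. So $Y$ has trivial local monodromy, and its two branches define a double cover that extends to all of $X$.

The link of any complex algebraic hypersurface in $\C^4$ is simply connected \cite[Theorem 5.2]{Mi}. By scaling, $X$ retracts onto its link at the origin. The cover is therefore trivial, and we may choose $Y$ single-valued on $X\setminus\Sigma$.

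The hypersurface $\{\delta=0\}$ is normal, because its singular set has codimension two in it. Hence $Y$ extends holomorphically to it and, near the origin, is the restriction of a power series. Since $Y(s^2\tau,s\xi)=s^4Y(\tau,\xi)$, it is the restriction of a polynomial
\[
Y=Y_0\tau^2+Y_1(\xi)\tau+Y_2(\xi)
\]
of weighted degree four. On $X$ we have $EY=0$ and $Y\tilde E=0$. Irreducibility and a comparison of degrees give $EY=\delta Y_0=Y\tilde E$ on $\C^4$. In particular $Y_0\ne0$. Evaluating $EY\tilde E$ in two ways gives $Y_0\tilde E=EY_0$, that is, $Y_0\tilde\Gamma=\Gamma Y_0$.

Since $\delta$ is irreducible, the matrices $\Gamma(\xi)$ have no common nonzero proper invariant subspace. The range of $Y_0$ is invariant, so $Y_0$ is invertible. Transposing the last identity shows that $Y_0Y_0^\top$ commutes with $\Gamma(\xi)$. By Schur's lemma it equals $cI$ with $c\neq0$. Take $S=c^{-1/2}Y_0$.
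\end{proof}

\begin{lemma}\label{le7}
Let $(C,\rho)$ be regular, let $\phi,\tilde\phi>0$, and assume \eqref{f1}. Then $L$ is conformal, and for some $k>0$,
\begin{equation}\label{f3}
\tilde W(e,\xi)=kW(Le,L\xi),\qquad\tilde\rho=kL^\top\rho L .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{le6} to $\tau\tilde\rho-\tilde\Gamma(L^{-1}\xi)$. This gives $\tilde\rho=S^\top\rho S$ and $\tilde W(e,\xi)=W(Se,L\xi)$. The symmetry of $\tilde W$ and (R2) show that $SL^{-1}$ is scalar. Since $\tilde\rho>0$, we obtain \eqref{f3} with $k>0$, and $\tilde e(\xi)=\pm k^{-1/2}L^{-1}e(L\xi)$.

Put $Q=L^{-\top}L^{-1}$. The second identity in \eqref{f1} becomes
\[
G_1=c\,G_2^{m/2},\qquad G_1=\frac{\nu\cdot Q\nu}{\nu\cdot\nu},\quad G_2=\frac{\xi\cdot Q\xi}{\xi\cdot\xi},\quad c>0,
\]
on the real sheet $\tau=p(\xi)^2$. Both $G_1$ and $G_2$ are rational on $X$, and $\xi$ is a holomorphic coordinate near that sheet. Hence $dG_1/G_1=(m/2)\,dG_2/G_2$ on the irreducible variety $X$. Remove $\Sigma$ and the zeros of the four numerators and denominators. On the remaining connected dense set,
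\[
|G_1|=c\,|G_2|^{m/2}.
\]

Fix a point of $\Sigma$, and let $K$ be the two-dimensional kernel of $E$ there. Since $\xi\cdot\xi\ne0$, the right side has a limit in $[0,\infty]$ at this point. By \eqref{f2}, every line in $K$ is a limit of the lines $\C\nu$. So the rational function $e\cdot Qe/e\cdot e$ has constant modulus on the projective line of $K$, and is a constant $c_K$. The quadratic form $Q-c_KI$ vanishes on $K$.

Suppose that $Q$ is not scalar. Then $Q-c_KI$ is a nonzero quadratic form with a linear factor, so $c_K$ is an eigenvalue of $Q$. Each eigenvalue accounts for at most two planes. There are thus at most six different planes $K$.

On the other hand, $K=\beta^\perp$ when $E=\beta\beta^\top$. For a given plane, $\Gamma(\xi)$ lies in the span of $\rho$ and $\beta\beta^\top$. Since $\hat W$ is nondegenerate, $\xi\xi^\top$ lies in a fixed two-dimensional space. Three pairwise nonproportional vectors $\xi$ have linearly independent squares $\xi\xi^\top$, so at most two directions $\xi$ occur. Each direction carries at most one orbit of $\Sigma$, because a cubic has at most one multiple root. The 16 orbits therefore give at least eight planes. This contradiction shows that $Q$ is scalar.
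\end{proof}

\emph{Proof of Theorem \ref{th2}.} In each case we show that $d\psi$ is conformal on a dense subset of $D$, hence everywhere. Then $\psi$ is a M\"obius map by Liouville's theorem if $n=3$, and is holomorphic if $n=2$. As it is the identity in $\Omega$, it is the identity everywhere.

(i) Lemma \ref{le7} gives conformality on a dense set. With $L=I$, \eqref{f3} gives $(\tilde C,\tilde\rho)=k(C,\rho)$, and then $\tilde a=a$ gives $\tilde\phi=k\phi$. These identities extend by continuity, with $k=\tr\tilde\rho/\tr\rho$.

(ii) Here $a=\phi\rho^{-1}|\xi|^{-m}$. Since $m\ne0$, \eqref{f1} shows that $|L\xi|/|\xi|$ is independent of $\xi$. So $L$ is conformal, and the conclusions follow from \eqref{a4}.

(iii) The minimal polynomial of $p^2$ over $\R(\xi)$ is a monic factor of $\det(\tau\rho-\Gamma)$. By Gauss's lemma its coefficients are polynomials, and it is weighted homogeneous. Its constant term divides
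\[
\det\Gamma=\mu^{n-1}(\lambda+2\mu)|\xi|^{2n}.
\]
Since $|\xi|^2$ is irreducible over $\R$, this term is $c|\xi|^{2j}$ with $c\neq0$ and $j\ge1$. The same holds for $\tilde p^2$. So \eqref{f1} implies that $|L\xi|^2$ is proportional to $|\xi|^2$. Hence $\psi$ is the identity, $\tilde p=p$ and $\tilde a=a$.

Let $\rho_-$ and $\rho_+$ be the smallest and largest eigenvalues of $\rho$. We claim that
\begin{equation}\label{f4}
\mu/\rho_-<(\lambda+2\mu)/\rho_+ .
\end{equation}
This holds in $\Omega$. If equality held at some point, the largest root would be multiple for $\xi$ an eigenvector belonging to $\rho_+$. So \eqref{f4} holds everywhere by continuity.

On the unit sphere in $\xi$ we have $p^2\ge(\lambda+2\mu)/\rho_+$. If $e\cdot\xi=0$, we would get $p^2=\mu|e|^2\le\mu/\rho_-$; thus $e\cdot\xi\ne0$. Along the sphere,
\[
d(p^2)=2(\lambda+\mu)(e\cdot\xi)\,e\cdot d\xi .
\]
So $\xi$ is a critical point exactly when $e$ is parallel to $\xi$. By \eqref{a2} and \eqref{f4}, this happens exactly when $\xi$ is an eigenvector of $\rho$. At such a point,
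\[
\frac{\rho\,\xi}{\lambda+2\mu}=\frac{\xi}{p^2},\qquad\frac{\phi}{\lambda+2\mu}=\frac a{p^2}.
\]
Hence $p$ and $a$ determine the two quotients in (iii).

Finally let $\tilde C=C$ and $\tilde M=M$, so that the media coincide. Let $\mathcal H^s$ be the closed space of $g\in H^s$ such that $(P-z)^{-1}g=0$ in $\Omega$ for all nonreal $z$. Its elements vanish in $\Omega$. By Lemma \ref{le3} and complex conjugation, $\rho^{-1/2}(f-\tilde f)$ belongs to some $\mathcal H^s$. The resolvent identity shows that $(P\pm{\rm i})^{-1}$ maps $\mathcal H^s$ injectively into $\mathcal H^{s+2}$. It therefore suffices to prove that $\mathcal H^0=0$.

On $\mathcal H^0$ the operator $(P-{\rm i})^{-1}$ is normal and injective, and it is compact by Rellich's theorem. If $\mathcal H^0\ne0$, there is consequently a smooth $u_0\neq0$, vanishing in $\Omega$, with $\mathcal Lu_0=\tau\rho u_0$ for some $\tau\in\R$. For isotropic $C$, this equation and its divergence show that $\mathbf u=(u_0,\nabla\cdot u_0)$ satisfies
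\[
|\Delta\mathbf u|\le c\,(|\mathbf u|+|\nabla\mathbf u|).
\]
Aronszajn's unique continuation theorem \cite{Ar} gives $u_0=0$, a contradiction. Thus $f=\tilde f$. \endproof

\section{Conclusion}

A single realization of a random source determines the geometry of the fastest wave in an unknown anisotropic body, provided that the strength is generic and positive there. In a generic three-dimensional medium it determines the stiffness, the density and the strength up to a common scalar function. With a known isotropic stiffness it determines the anisotropic density and the strength.

The remaining ambiguities cannot be removed using $p$ and $a$ alone. Multiplying $(C,\rho,\phi)$ by a positive function changes neither of them. Also, let $m=2$, take an isotropic medium with scalar density, and let $\psi$ be any diffeomorphism fixing $\Omega$. Then \eqref{f3} with $k=1$, together with $\tilde\phi=\phi\circ\psi$, defines a second medium and strength satisfying \eqref{a4}. We do not know whether the full data remove these ambiguities or determine $M$. It also remains to treat degenerate strengths and sources that occupy only part of the body, and to prove stability estimates.

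\end{document}
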